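\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\G}{{\Gamma}}
\newcommand{\bX}{{\overline X}}
\newcommand{\rk}{\operatorname{rk}}
\renewcommand{\phi}{\varphi}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title{Hyperbolicity of generic projections in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a generic projection into $\PP^{n+1}$ of an $n$-dimensional Kobayashi hyperbolic projective variety is again Kobayashi hyperbolic, provided that the variety is embedded by the forms of degree $d\ge 10^{12}$. The bound depends neither on the variety nor on its dimension. More generally, without any hyperbolicity assumption, every entire curve in such a projection lifts to the variety. Thus every normal hyperbolic projective variety is the normalization of a hyperbolic hypersurface. For smooth hyperbolic surfaces, any embedding may be used.
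\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns the projection method for producing Kobayashi hyperbolic hypersurfaces. One starts with a hyperbolic projective variety $X$ of dimension $n$ and asks whether its image $\bX$ under a generic linear projection to $\PP^{n+1}$ is hyperbolic. Shiffman and Zaidenberg \cite[Theorems 2.5 and 3.17]{SZ} proved that it is when $X$ is the cartesian square of a generic curve of genus $g\ge2$, or the symmetric square of a generic curve of genus $g\ge3$. Ciliberto and Zaidenberg \cite{CZ} did the same for the symmetric cube of a generic curve of genus $g\ge7$. These proofs depend on the genus of the double or triple curve of $\bX$, and we know of no earlier result for $n\ge4$. A special projection of a hyperbolic surface may fail to be hyperbolic \cite{KZ}.

Much more is known about smooth hypersurfaces. Duval \cite{Du} found a hyperbolic sextic in $\PP^3$, and general hypersurfaces of large degree are hyperbolic in every dimension (see Brotbek \cite{Br}). In recent preprints, Guo, Hou and Xie obtain the optimal degrees for general surfaces \cite{GHX2} and for almost all hypersurfaces of large dimension \cite{GHX1}. These theorems do not apply to generic projections, which are singular in codimension one.

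Our main result (Theorem \ref{main}) is that the projection method works for all varieties in all dimensions, after one fixed Veronese re-embedding. Namely, {\it if $X\subset\PP^N$ is any projective variety of dimension $n$, and $\pi:X\to\PP^m$, $m\ge n+1$, is given by generic forms of degree $d\ge10^{12}$, then every entire curve in $\bX=\pi(X)$ lifts to $X$. In particular, $\bX$ is hyperbolic if and only if $X$ is.} Here a generic projection means one in a nonempty Zariski open set. The same holds for the embedding by any sufficiently ample complete linear system (Corollary \ref{ample}). Both classes of surfaces in \cite{SZ} therefore have analogues in every dimension (Example \ref{classes}).

The preimage of an entire curve in $\bX$ is a multivalued curve in $X$. In \S\ref{s1} we bound its average ramification independently of $n$. In \S\ref{s2} we reduce the theorem to the ampleness of a line bundle on a variety of osculating spaces, which is a Zariski open condition on $\pi$. In \S\ref{s3} we prove the required positivity for one projection, whose components are sums of high powers with generic coefficients. The theorem is deduced in \S\ref{s4}.

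The strategy of checking an open condition on Wronskians at an equation of Fermat type is due to Brotbek \cite{Br}; see also \cite{BD,Xie}. Degree bounds for a moving subspace containing a Veronese vector, such as the one which ends \S\ref{s3}, also appear in \cite{GHX1}. To obtain a degree independent of the dimension, we let each component of $\pi$ have a bounded number of terms, and we distribute these terms along the edges of an expander graph.

One would like to dispense with the re-embedding when $X$ is hyperbolic. In \S\ref{s5} we do this for all smooth hyperbolic surfaces, and for the cartesian and symmetric powers of generic curves of large genus. We have not settled this question for arbitrary $X$ of dimension $n\ge3$.

\section{Generic projection of a variety into $\PP^m$}\label{s1}

In \S\S\ref{s1}--\ref{s4}, $X\subset\PP^N$ is a complex projective variety of dimension $n\ge1$, possibly singular, and $A=\OO_X(1)$. We write line bundles on $X$ additively. Let $B$ be a globally generated line bundle such that $2A-B$ is nef; the main case is $B=0$. Let $V_k\subset H^0(X,kA+B)$ be the span of the products of forms of degree $k$ with sections of $B$. We fix
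\begin{equation}\label{setup}
d\ge10^{12},\qquad m\ge n+1,\qquad H=dA+B,\qquad V_d\subset V\subset H^0(X,H),
\end{equation}
where $V$ is a linear subspace. The system $V$ embeds $X$, and the linear projections to $\PP^m$ of this embedding are given by the tuples $s=(s_0,\dots,s_m)\in V^{m+1}$. As is classical, a generic $s$ has no common zero and defines a finite morphism $\pi:X\to\PP^m$ which is birational onto its image $\bX$.

\begin{lem}\label{indep}
For generic $s$, the points of each fiber of $\pi$ are linearly independent in $\PP^N$.
\end{lem}

\begin{proof}
Consider a minimal linearly dependent set of $j$ distinct points of $X$, so that $3\le j\le N+2$. The last point lies in the span of the others. Hence these sets form a family of dimension at most $(j-1)n+j-2$. Any $j-1$ of the points are independent, so for each point there is a product of two linear forms which is nonzero there and vanishes at all the other points. Thus the $j$ points impose independent conditions on $V$. The tuples $s$ whose values at these points form a matrix of rank $\le1$ therefore have codimension $(j-1)m>(j-1)n+j-2$.
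\end{proof}

Let $f:\C\to\bX$ be a nonconstant holomorphic map. The analytic set $\{(z,x):\pi(x)=f(z)\}$ is finite over $\C$. Outside a discrete subset of $\C$ it is an unramified covering, with $k\ge1$ sheets, say. We call $k$ the {\it number of branches} of $f$. If $k=1$, then $f$ lifts holomorphically to $X$. In general, there is a connected Riemann surface $Y$ with a finite map $z:Y\to\C$ on which all the branches $x_1,\dots,x_k:Y\to X$ are single-valued.

We use Nevanlinna theory on $Y$; see \cite{No,Va}. Counting functions $N(R,\cdot)$ and characteristic functions $T_\phi(R,L)$ are divided by the degree of $z$, and $M_R$ denotes the mean over $\{|z|=R\}\subset Y$. Up to $O(1)$, the function $T_\phi(R,L)$ is additive and functorial in $L$, and it is bounded below if a positive multiple of $L$ is globally generated. For a meromorphic function $\phi\not\equiv0$ on $Y$, the lemma on the logarithmic derivative states that
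\begin{equation}\label{ldl}
M_R\log^+|\phi^{(a)}/\phi|=O(\log^+T_\phi(R)+\log R)
\end{equation}
outside a set of radii of finite measure. All derivatives are taken with respect to $z$.

Put $T(R)=T_f(R,\OO(1))/d$. Since $\pi\circ x_i=f\circ z$ and $B$ is globally generated,
\begin{equation}\label{heights}
T_{x_i}(R,H)=d\,T(R)+O(1),\qquad T_{x_i}(R,A)\le T(R)+O(1).
\end{equation}
Let $D_i=\sum_\eta\operatorname{ord}_\eta(z-z(\eta))\,\eta$, the sum being taken over the points $\eta\in Y$ near which $x_i$ is not a holomorphic function of $z$.

\begin{prop}\label{ram}
If $s$ is as in Lemma \ref{indep}, then
$$\sum_{i=1}^kN(R,D_i)\le4k\,T(R)+O(1).$$
\end{prop}

\begin{proof}
By Lemma \ref{indep}, some $k\times k$ minor $\Delta$ of the homogeneous coordinates of $x_1,\dots,x_k$ is not identically zero. By the First Main Theorem and (\ref{heights}), the counting function of its zeros is at most $kT(R)+O(1)$.

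Fix $\eta\in Y$, and consider a cycle of length $c\ge2$ of the local monodromy around $z(\eta)$. Put $u=(z-z(\eta))^{1/c}$. The branches in this cycle have homogeneous coordinates $\xi(\omega u)$, where $\omega^c=1$ and $\xi$ is a holomorphic germ in $\C^{N+1}\setminus\{0\}$. Write $\xi(u)=\sum_{a=0}^{c-1}u^a\xi_a(u^c)$. The exterior product of these $c$ vectors is then divisible by $u^{c(c-1)/2}=(z-z(\eta))^{(c-1)/2}$. Since $(c-1)/2\ge c/4$, summing over the cycles gives $\operatorname{div}\Delta\ge\frac14\sum D_i$.
\end{proof}

\section{A variety of osculating spaces}\label{s2}

From now on we set
$$q=216\cdot48=10368,\qquad \ell=8q=82944.$$
Let $G$ be the Grassmannian of $\ell$-dimensional quotients $\psi$ of $V$, and let $P$ be its Pl\"ucker line bundle. On $X\times X\times G$ we denote the two pull-backs of $H$ by $H_1$ and $H_2$.

For $x,y\in X$, not necessarily distinct, put
$$E(x,y)=H^0\bigl(X,H\otimes\OO_X/\mathfrak m_x^\ell\mathfrak m_y^\ell\bigr).$$
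In an affine chart containing $x$ and $y$, each monomial of degree $2\ell$ is congruent modulo $\mathfrak m_x^\ell\mathfrak m_y^\ell$ to a polynomial of lower degree. Also, some section of $B$ is nonzero at both points. Hence
\begin{equation}\label{onto}
V_k\longrightarrow H^0\bigl(X,(kA+B)\otimes\OO_X/\mathfrak m_x^\ell\mathfrak m_y^\ell\bigr)\quad\text{is onto for } k\ge2\ell.
\end{equation}
In particular, $E(x,y)$ is a quotient of $V$.

Let $\hat X$ be the complement of the zero section in the dual of $H$. We regard elements of $V$ as functions on $\hat X$. Fix a partition of $X$ into finitely many smooth locally closed strata. Let $\hat x,\hat y:(\C,0)\to\hat X$ be holomorphic germs, each lying over a single stratum, and let $x,y\in X$ be the points under $\hat x(0),\hat y(0)$. Consider the map
\begin{equation}\label{osc}
\psi:V\to\C^\ell,\qquad g\longmapsto\Bigl(\frac{d^a}{dz^a}\bigl[g(\hat x(z))-g(\hat y(z))\bigr]_{z=0}\Bigr)_{0\le a<\ell}.
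\end{equation}
We define $Q\subset X\times X\times G$ to be the Zariski closure of the set of all the resulting triples $(x,y,\psi)$ with $\psi$ surjective. It is invariant under the exchange of $x$ and $y$.

\begin{lem}\label{Q}
We have $\dim Q\le2(n+1)\ell$. For each $(x,y,\psi)\in Q$, the map $\psi$ factors through $E(x,y)$.
\end{lem}

\begin{proof}
The triple defined by (\ref{osc}) depends algebraically on the $(\ell-1)$-jets of two germs in smooth varieties of dimension $\le n+1$. This gives the first assertion.

Let $I_{13},I_{23}$ be the ideals of the indicated diagonals in $X^3$. The subscheme defined by $I_{13}^\ell I_{23}^\ell$ is finite over the first two factors. Restrict to it the bundle $H$ from the third factor, and let $\EE$ be the direct image on $X\times X$. This construction commutes with base change. So $\EE$ has fibers $E(x,y)$, and it is a quotient of $V\otimes\OO$ by (\ref{onto}). The condition that $\psi$ factor through $E(x,y)$ is therefore closed. It clearly holds for the maps (\ref{osc}).
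\end{proof}

For $s\in V^{m+1}$ we put
$$Q_s=\{(x,y,\psi)\in Q:\ s(x)\wedge s(y)=0,\ \ \psi(s_0)=\dots=\psi(s_m)=0\}.$$
These sets are the fibers of a projective family over $V^{m+1}$. Consider the line bundle
$$L=dP-(\ell d+4\ell^2-1)H_1 .$$

\begin{prop}\label{crit}
Suppose that $s$ is as in Lemma \ref{indep} and that $L$ is ample on $Q_s$. Then every nonconstant entire curve in $\bX$ has only one branch.
\end{prop}

\begin{proof}
Suppose that $f$ has $k\ge2$ branches. Replacing $f$ by $f\circ\exp$, we may assume that $T(R)/\log R\to\infty$. Choose a holomorphic lift $\hat f:\C\to\C^{m+1}\setminus\{0\}$. Each branch $x_i$ has a unique lift $\hat x_i:Y\to\hat X$ with $s(\hat x_i)=\hat f$. For $i\ne j$ define a holomorphic map $\Phi:Y\to V^*$ by $\Phi(g)=g(\hat x_i)-g(\hat x_j)$. It annihilates $s_0,\dots,s_m$. Since $s$ has no common zero, $\|\Phi\|=O(\|\hat f\|)$.

Take $\ell$ points of $Y$ at which $x_i\ne x_j$ and at which $f$ has distinct values. The corresponding $2\ell$ points of $X$ impose independent conditions on $V$, so the $\ell$ values of $\Phi$ are linearly independent. Hence the meromorphic vector
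$$W=\Phi\wedge\Phi'\wedge\dots\wedge\Phi^{(\ell-1)}$$
is not identically zero, and it defines a holomorphic map $[W]:Y\to G$. Outside a discrete subset of $Y$, the value of $F=(x_i,x_j,[W])$ is a triple given by (\ref{osc}). Thus $F$ maps $Y$ into $Q_s$. The ampleness of $L$ and (\ref{heights}) give
\begin{equation}\label{lower}
T_F(R,P)\ge(\ell d+4\ell^2-1)\,T(R)-O(1).
\end{equation}

Each nonzero coordinate of $W$ is the Wronskian of some coordinates $\phi_1,\dots,\phi_\ell$ of $\Phi$. It equals $\phi_1\cdots\phi_\ell\det(\theta_b^{(a)}/\theta_b)$, where $\theta_b=\phi_b/\phi_1$ has characteristic $O(T(R))$. By (\ref{ldl}),
$$M_R\log\|W\|\le\ell d\,T(R)+o(T(R))$$
outside a set of finite measure. The operator $(z-z(\eta))\,d/dz$ preserves holomorphic germs at any $\eta\in Y$. So the polar divisor of $\Phi^{(a)}$ is at most $a(D_i+D_j)$, and Jensen's formula yields
\begin{equation}\label{upper}
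T_F(R,P)\le\ell d\,T(R)+\binom\ell2N(R,D_i+D_j)+o(T(R)).
\end{equation}
By Proposition \ref{ram}, the average of $N(R,D_i+D_j)$ over all pairs $i\ne j$ is at most $8T(R)+O(1)$. Averaging (\ref{lower}) and (\ref{upper}), we obtain $4\ell^2-1\le4\ell(\ell-1)$, a contradiction.
\end{proof}

\section{A projection built on an expander graph}\label{s3}

Put $M=m+1$. Marcus, Spielman and Srivastava \cite{MSS} proved that for all $D\ge3$ and $v\ge1$ there is a $D$-regular bipartite graph with $v$ vertices on each side, possibly with multiple edges, whose adjacency eigenvalues, apart from one copy each of $D$ and $-D$, have absolute value at most $2\sqrt{D-1}$. We fix such a graph with $D=36$ and $v=6M$. It has $216M$ edges, which we divide arbitrarily into $M$ {\it blocks} of $216$ edges, numbered $0,\dots,m$.

Let $S$ be a set of at most $M$ vertices, with $S_1$ and $S_2$ its parts on the two sides. The $v\times v$ adjacency matrix between the sides differs from the constant matrix $(36/v)$ by a matrix of norm at most $12$. So the number of edges with both ends in $S$ is at most
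\begin{equation}\label{mix}
\frac{36}{6M}|S_1||S_2|+12\sqrt{|S_1||S_2|}\le\frac{15}2\,|S|.
\end{equation}

Attach a generic linear form on $\PP^N$ to each vertex. Then any $p\le n$ of these forms cut $X$ in dimension $n-p$, and no $n+1$ of them have a common zero on $X$. Let $\sigma_e,\tau_e$ be the forms at the two ends of an edge $e$. We call $e$ {\it live} at a point $x\in X$ if $\sigma_e\tau_e$ is nonzero at $x$. We call it live along a curve if it is live at a general point of the curve.

\begin{lem}\label{edge}
Let $x:\G\to X$ be a nonconstant morphism from a smooth connected projective curve. Discard fewer than $M/4$ blocks. Then some edge $e$ in the remaining blocks is live along $x$ and satisfies
$$\deg\bigl((\sigma_e/\tau_e)\circ x\bigr)\ge\tfrac27\deg x^*A.$$
\end{lem}

\begin{proof}
Write $h_x=\deg x^*A$. For a live edge $e$, the left side equals $h_x-b_e$, where $b_e$ is the degree of the divisor of common zeros of $x^*\sigma_e$ and $x^*\tau_e$. For $\gamma\in\G$ and $k\ge1$, let $S_{\gamma,k}$ be the set of vertices whose forms vanish at $\gamma$ to finite order $\ge k$. Then $|S_{\gamma,k}|\le n$ and $\sum|S_{\gamma,k}|\le12Mh_x$. Since $b_e$ is the number of pairs $(\gamma,k)$ for which $S_{\gamma,k}$ contains both ends of $e$, (\ref{mix}) gives $\sum b_e\le90Mh_x$.

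At most $36n<36M$ edges are not live, and fewer than $54M$ have been discarded. More than $126M$ live edges remain, so one of them has $b_e\le\frac57h_x$.
\end{proof}

We now write down the projection. Put
$$t=47,\qquad r=\lfloor(d-6\ell)/t\rfloor,\qquad d_1=d-4\ell-rt.$$
Since $141\ell^2+6\ell<10^{12}$, we have
\begin{equation}\label{num}
r\ge3\ell^2,\qquad d-6\ell-46\le rt\le d-6\ell,\qquad d_1\ge2\ell.
\end{equation}
For each edge $e$ and $0\le j\le t$, choose a coefficient $a_{e,j}\in V_{d_1}$, and set
\begin{equation}\label{special}
w_{e,j}=\sigma_e^{rj}\tau_e^{r(t-j)},\qquad g_{e,j}=a_{e,j}(\sigma_e\tau_e)^{2\ell}w_{e,j},\qquad
s_i=\sum_{e\in\text{block }i}\ \sum_{j=0}^tg_{e,j}.
\end{equation}
Thus each $s_i\in V$ is a sum of $q$ terms.

Let $(x,y,\psi)\in Q$. If $x\ne y$, let $1_x$ and $1_y$ be the idempotents of $\OO_X/\mathfrak m_x^\ell\mathfrak m_y^\ell$ supported at $x$ and $y$. If $x=y$, we use these symbols for $1$ and $0$, respectively. Call the triple {\it oriented} if $\psi(1_xE(x,y))$ has dimension at least $\ell/2$. Every triple is oriented, possibly after exchanging $x$ and $y$.

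Let $C_i$ be the span of the vectors $\psi(1_yg_{e,j})$ with $e$ in block $i$. The {\it defect} of block $i$ at the triple is the dimension of the space of linear relations modulo $C_i$ among the vectors $\psi(1_xg_{e,j})$, where $0\le j\le t$ and $e$ runs over the edges of block $i$ which are live at $x$. Note that $1_xg_{e,j}=0$ if $e$ is not live at $x$, and likewise for $y$.

\begin{lem}\label{gen}
For generic coefficients $a_{e,j}$, the following hold.

\noindent{\rm(a)} The sections $s_0,\dots,s_m$ have no common zero on $X$.

\noindent{\rm(b)} At each oriented triple of $Q$, fewer than $M/4$ blocks have defect $\ge32$.
\end{lem}

\begin{proof}
(a) The points of $X$ at which exactly $p$ of the vertex forms vanish form a set of dimension $\le n-p$. At such a point $x$, at most $36p/216=p/6$ blocks have no live edge. For each other block, $s_i(x)=0$ is a nontrivial linear condition on the coefficients of that block. As $M-p/6>n-p$, (a) follows.

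(b) Fix an oriented triple and a block $i$. By (\ref{onto}), the restrictions $1_xa_{e,j}$ and $1_ya_{e,j}$ may be prescribed independently. Fix the latter; this fixes $C_i$, and $\dim C_i\le q$. The image of $\psi(1_xE(x,y))$ modulo $C_i$ has dimension $u\ge\ell/2-q=3q$. For $e$ live at $x$, the class of $\psi(1_xg_{e,j})$ in this image is a surjective linear function of $1_xa_{e,j}$. So the defect is the dimension of the kernel of an arbitrary $u\times q'$ matrix, where $q'\le q$. The condition that it be at least $32$ has codimension at least
$$32(u-q'+32)\ge64q=8\ell.$$
Different blocks have independent coefficients. Hence the coefficients for which (b) fails at the given triple form a set of codimension at least $2M\ell$. This exceeds $\dim Q$ by Lemma \ref{Q}. Since all these conditions are constructible in the triple and the coefficients, (b) follows.
\end{proof}

\begin{prop}\label{nef}
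Let $s$ be given by {\rm(\ref{special})}, with coefficients as in Lemma \ref{gen}. Then $dP-(\ell d+4\ell^2)H_1$ is nef on $Q_s$.
\end{prop}

\begin{proof}
Let $(x,y,\psi):\G\to Q_s$ be a morphism from a smooth connected projective curve, where $\psi:V\otimes\OO_\G\to\Psi$ is a quotient bundle of rank $\ell$. By Lemma \ref{gen}(a) and the equation $s(x)\wedge s(y)=0$, we have $x^*H\simeq y^*H$. Write the degree of this bundle as $dh$. We must prove that
\begin{equation}\label{goal}
\deg\Psi\ge(\ell d+4\ell^2)h.
\end{equation}
This is clear if $h=0$, so let $h>0$. By the assumptions on $B$, the degrees $h_x=\deg x^*A$ and $h_y=\deg y^*A$ satisfy
\begin{equation}\label{hxy}
(1-2/d)h\le h_x,\,h_y\le h.
\end{equation}
Let $I_x,I_y$ be the ideals of the graphs of $x,y$ in $\G\times X$. By Lemma \ref{Q}, $\psi$ factors through the pull-back $\EE_\G$ of $\EE$, which is the direct image on $\G$ of $H\otimes\OO/I_x^\ell I_y^\ell$.

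\smallskip\noindent{\it Claim 1: Every coherent quotient $\mathcal F$ of $\Psi$ has $\deg\mathcal F\ge(d-4\ell)h\,\rk\mathcal F$.}

\smallskip
Filter $\EE_\G$ by means of the ideals
$$\OO\supset I_x\supset\dots\supset I_x^\ell\supset I_x^\ell I_y\supset\dots\supset I_x^\ell I_y^\ell.$$
Each graded piece is the restriction of some $H\otimes I_x^aI_y^b$, with $a+b<2\ell$, to one of the two graphs. The ideal $I_x$ is generated by $2\times2$ minors, which are sections of $x^*A\boxtimes A$, and similarly for $I_y$. Hence each graded piece is a quotient of a direct sum of line bundles of degree at least $dh-2(a+b)h\ge(d-4\ell)h$. The same is true of the graded pieces of the induced filtration of $\mathcal F$, and the claim follows.

\smallskip
If the maps $x$ and $y$ are distinct, let $Z_0$ be the divisor of common zeros of the $2\times2$ minors of their homogeneous coordinates, and put $Z=2\ell Z_0$. If $x=y$, put $Z=0$. In both cases $\deg Z\le4\ell h$. The idempotents $1_x,1_y$ are defined over $\G\setminus Z$, so $\psi(1_xg_{e,j})$ is a rational section of $\Psi$.

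\smallskip\noindent{\it Claim 2: If $e$ is live along $x$, then $\psi(1_xg_{e,j})/x^*w_{e,j}$ defines a homomorphism $x^*(rtA)(-Z)\to\Psi$ on all of $\G$. The same holds for $y$.}

\smallskip
We work near $\gamma\in\G$, with a local equation $\zeta$ of $Z$. First, $\zeta1_x$ extends to a section $u$ of $\OO/I_x^\ell I_y^\ell$ with $uI_x^{2\ell}=0$. This is clear if $\gamma\notin Z$. Otherwise, choose an affine coordinate $\xi$ on $\PP^N$ such that $\xi(x)-\xi(y)$ is a local equation of $Z_0$. We may take
$$\zeta=\bigl((\xi-\xi(y))-(\xi-\xi(x))\bigr)^{2\ell}=u+u',\qquad u\in I_y^\ell,\quad u'\in I_x^\ell,$$
and this $u$ has the required properties.

Now trivialize $A$ near $x(\gamma)$. Since $\sigma_e-\sigma_e(x)\in I_x$, the binomial formula shows that $\sigma_e^{2\ell+rj}$ is divisible by $\sigma_e(x)^{rj}$ modulo $I_x^{2\ell}$. The same argument applies to $\tau_e$. So $ug_{e,j}$ is divisible by $x^*w_{e,j}$, which proves the claim.

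\smallskip
We may assume that the triple at a general point of $\G$ is oriented. By Lemmas \ref{gen}(b) and \ref{edge}, there is a block $i$ of defect $\le31$ at a general point of $\G$, containing an edge $e_0$ which is live along $x$ and for which the function $U=(\sigma_{e_0}/\tau_{e_0})^r\circ x$ satisfies
\begin{equation}\label{U}
\deg U\ge\tfrac27rh_x\ge\tfrac27(r-1)h.
\end{equation}
Put $\nu=rt\min(h_x,h_y)-\deg Z$. By (\ref{num}) and (\ref{hxy}),
\begin{equation}\label{nu}
(d-10\ell-48)h\le\nu\le(d-6\ell)h.
\end{equation}
For a coherent sheaf $\mathcal F$ on $\G$, write $\deg_\nu\mathcal F=\deg\mathcal F-\nu\rk\mathcal F$.

Choose invertible subsheaves $\NN_x\subset x^*(rtA)(-Z)$ and $\NN_y\subset y^*(rtA)(-Z)$ of degree $\nu$. Let $J_x$ be the set of pairs $(e,j)$ with $e$ in block $i$ and live along $x$. Define $J_y$ likewise, except that $J_y=\emptyset$ if $x=y$. Claim 2 gives a homomorphism
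$$\beta:\NN_x^{\oplus J_x}\oplus\NN_y^{\oplus J_y}\longrightarrow\Psi,$$
whose source is semistable of slope $\nu$. Let $K=\ker\beta$. Claim 1 and (\ref{nu}) give $\deg_\nu\operatorname{coker}\beta\ge0$, whence $\deg_\nu K\ge-\deg_\nu\Psi$.

Let $K'$ be the image of $K$ under the projection to the $t+1$ summands $\NN_x$ belonging to $e_0$. The kernel of $K\to K'$ has $\deg_\nu\le0$ by semistability, so
$$\deg_\nu K'\ge-\deg_\nu\Psi.$$
By the definition of the defect, $\rk K'\le31$. Moreover, the equation $\psi(s_i)=0$ says that the vector with entries $x^*w_{e,j}$ and $y^*w_{e,j}$ is a rational section of $K$. Therefore the saturation $K''$ of $K'\otimes\NN_x^{-1}$ in $\OO_\G^{t+1}$ has rank $\le31$ and degree $\ge-\deg_\nu\Psi$, and it has $(1,U,\dots,U^t)$ as a rational section.

The annihilator of $K''$ has the same degree as $K''$, and has rank at least $48-31=17$. It lies in the annihilator of $(1,U,\dots,U^t)$, which is the semistable bundle $U^*\OO_{\PP^1}(-1)^{\oplus t}$. Hence $\deg K''\le-17\deg U$, so that $\deg\Psi\ge\ell\nu+17\deg U$. By (\ref{num}), (\ref{U}) and (\ref{nu}),
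$$\deg\Psi\ge\Bigl(\ell d-10\ell^2-48\ell+\tfrac{34}7(3\ell^2-1)\Bigr)h\ge(\ell d+4\ell^2)h.$$
This is (\ref{goal}).
\end{proof}

\section{Hyperbolic hypersurfaces with a given normalization}\label{s4}

We can now combine Propositions \ref{crit} and \ref{nef}.

\begin{thm}\label{main}
Let $X\subset\PP^N$ be a projective variety of dimension $n$, and let $m\ge n+1$. Embed $X$ by the forms of degree $d\ge10^{12}$, or more generally by a linear system $V$ as in {\rm(\ref{setup})}. Let $\pi:X\to\bX\subset\PP^m$ be a generic projection. Then every holomorphic map $\C\to\bX$ lifts to a holomorphic map $\C\to X$. In particular, $\bX$ is Kobayashi hyperbolic if and only if $X$ is.
\end{thm}

\begin{proof}
Let $s$ be as in Proposition \ref{nef}. On $Q_s$ we have $H_1\simeq H_2$, so $P+2H_1$ is ample there. The bundle $L$ is a linear combination with positive coefficients of $P+2H_1$ and of the nef bundle $dP-(\ell d+4\ell^2)H_1$. Thus $L$ is ample on $Q_s$.

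Ampleness on the fibers of a proper morphism is a Zariski open condition on the base, with no flatness assumption \cite[Theorem 1.2.17]{La}. Hence a generic element of $V^{m+1}$ satisfies the hypotheses of Proposition \ref{crit}, and every entire curve in $\bX$ lifts.

By Brody's theorem \cite[(3.6.3)]{Ko}, a compact complex space is hyperbolic exactly when it has no nonconstant entire curve. The last assertion now follows from the lifting property and the finiteness of $\pi$.
\end{proof}

\begin{cor}\label{ample}
Every projective variety $X$ has a line bundle $H_0$ with the following property. If $H-H_0$ is nef, then $H$ is very ample, and the conclusions of Theorem \ref{main} hold for the embedding by the complete linear system $|H|$.
\end{cor}

\begin{proof}
By Fujita's vanishing theorem and Castelnuovo--Mumford regularity \cite[Theorem 1.4.35 and \S1.8]{La}, there is a line bundle $L_0$ whose sum with any nef line bundle is very ample. Fix $d=10^{12}$. Every $H$ is numerically equivalent to $(d+1)A+F$, where $A$ is a line bundle and $F$ belongs to a fixed finite set of line bundles. If $H_0$ is sufficiently ample and $H-H_0$ is nef, then $A-L_0$, $A+F-L_0$ and $A-F$ are nef. Thus $A$ and $B=H-dA$ are very ample and $2A-B$ is nef, so Theorem \ref{main} applies.
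\end{proof}

Since $\pi$ is finite and birational onto its image, we also obtain:

\begin{cor}
Every normal Kobayashi hyperbolic projective variety of dimension $n$ is the normalization of a Kobayashi hyperbolic hypersurface in $\PP^{n+1}$.
\end{cor}

\begin{ex}\label{classes}
Take for $X$ a product of $n$ smooth curves of genus $\ge2$, or any compact manifold covered by a bounded symmetric domain. For every $n$, this gives hyperbolic hypersurfaces in $\PP^{n+1}$ whose normalizations are C-hyperbolic, i.e., have a covering whose points are separated by bounded holomorphic functions.

We may also take the symmetric power $C_n$ of a curve $C$ of genus $g\ge3$ with general moduli. By \cite[Corollary 3.2]{SZ}, $C_n$ is hyperbolic exactly when $g\ge2n-1$. It is thus the normalization of a hyperbolic hypersurface in exactly this range.
\end{ex}

\begin{rem}
The constant $10^{12}$ has not been optimized, but the lifting statement fails for $d=2$. Indeed, a generic map $\PP^2\to\PP^3$ given by quadrics has the Steiner surface as its image. Each of its three double lines is covered twice by a line, with two branch points. The inclusion of $\C$ into such a double line does not lift.
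\end{rem}

\section{Projections of arbitrary embeddings}\label{s5}

For surfaces, the classical description of a generic projection allows us to treat every embedding. The next proposition contains the hyperbolicity assertions of \cite[Theorems 2.5 and 3.17]{SZ}.

\begin{prop}
Let $X\subset\PP^N$ be a smooth Kobayashi hyperbolic surface. Then a generic projection $\bX\subset\PP^3$ is Kobayashi hyperbolic.
\end{prop}

\begin{proof}
Since $X$ contains no rational curves, $K_X$ is nef. The surface $\bX$ has ordinary singularities (see \cite[\S1]{SZ}). An entire curve which is not contained in the double curve lifts to $X$. So it suffices to show that the normalization $S$ of any component of the double curve has genus $g_S\ge2$.

Let $Y$ be the normalization of the preimage of this component in $X$. It is a double cover of $S$, ramified exactly over the pinch points of the component; let $p$ be their number. Let $x:Y\to X$ be the natural map, and let $y$ be its composite with the covering involution. Put $h=\deg x^*\OO(1)$. The homomorphism
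$$d\pi_x-d\pi_y:\ x^*T_X\oplus y^*T_X\longrightarrow(\pi\circ x)^*T_{\PP^3}$$
has kernel $T_Y$ and is surjective away from the pinch points. At a pinch point, $\pi(u,v)=(u,v^2,uv)$ in suitable coordinates, with $x=(0,v)$ and $y=(0,-v)$. The image is then generated by $(1,0,0)$, $(0,v,0)$ and $(0,0,v)$, so the cokernel has length $2$. Hence $\deg K_Y=2\deg x^*K_X+4h-2p$, and the Riemann--Hurwitz formula gives
$$4(g_S-1)=2\deg x^*K_X+4h-3p.$$
Both $x^*\OO(1)$ and $y^*\OO(1)$ are the pull-back of $\OO_{\PP^3}(1)$. For a general linear form $\lambda$ on $\PP^N$, the section $x^*\lambda-y^*\lambda$ of this bundle has finitely many zeros, and these include the ramification points. Thus $p\le h$, and $4(g_S-1)\ge h>0$.
\end{proof}

For powers of a curve, a large genus can replace the re-embedding.

\begin{prop}
Let $C$ be a curve of genus $g$ with general moduli, and let $n\ge2$. Let $X=C^n$ with $g\ge2n+1$, or let $X=C_n$ with $g\ge2n(n+1)-1$. Then, for every projective embedding of $X$, a generic projection $\bX\subset\PP^{n+1}$ is Kobayashi hyperbolic.
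\end{prop}

\begin{proof}
By Mather's theorem \cite{Ma} (see also \cite{BE}), each fiber of a generic projection of a smooth $n$-fold to $\PP^{n+1}$ has at most $n+1$ distinct points. So a nonconstant entire curve in $\bX$ has $k\le n+1$ branches. If $X=C^n$, summing any one coordinate over the branches gives a holomorphic map $\C\to C_k$. If $X=C_n$, summing the branches as divisors gives a holomorphic map $\C\to C_{kn}$. These symmetric powers are hyperbolic by \cite[Corollary 3.2]{SZ}, so the maps are constant. The branches then take only finitely many values, a contradiction.
\end{proof}

\end{document}
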